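\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title[Quasilinear Schr\"odinger equations]{Quasilinear Schr\"odinger equations with quadratic interactions: the sharp regularity threshold}
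\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that general quasilinear Schr\"odinger systems with quadratic interactions are locally well-posed in the spaces $l^1H^s$ of Marzuola, Metcalfe and Tataru with one derivative less than was previously required. The condition is $s>\frac d2+2$ if the metric depends on $(u,\nabla u)$, and $s>\frac d2+1$ if it depends on $u$ alone. This holds for small data with a metric of any signature, and for large nontrapping data with an elliptic metric. Norm inflation at the endpoints shows that both ranges are optimal, the first one for $d\ge2$. The main tool is a local smoothing norm which is dual to Mizohata's condition along Lipschitz curves.
\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem for the quasilinear Schr\"odinger systems
\begin{equation}\label{eq1}
iu_t+g^{jk}(u,\nabla u)\p_j\p_ku=F(u,\nabla u),\qquad u(0)=u_0,
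\end{equation}
and
\begin{equation}\label{eq2}
iu_t+\p_j\big(g^{jk}(u)\p_ku\big)=F(u,\nabla u),\qquad u(0)=u_0,
\end{equation}
where $u:\R\times\R^d\to\CC^m$. The real symmetric matrix $g$ and the nonlinearity $F$ are smooth in the real sense, so complex conjugates may appear. We assume that
\begin{equation}\label{gF}
g(0)=g_0=\operatorname{diag}(1,\pm1,\dots,\pm1),\qquad F(y,z)=O(|y|^2+|z|^2)\ \text{ near }0 .
\end{equation}
If $u$ solves \eqref{eq1}, then $(u,\nabla u)$ solves a system of the form \eqref{eq2}. The Sobolev exponents for the two problems therefore differ by one.

The linearization of \eqref{eq2} has first order terms with coefficients of size $|u|+|\nabla u|$. By the work of Mizohata \cite{Miz}, such coefficients must in general be integrable along bicharacteristics, and no $H^s$ bound ensures this. The first general existence theorems, due to Kenig, Ponce and Vega \cite{KPV} and to Kenig, Ponce, Rolvung and Vega \cite{KPRV}, use weighted spaces of high regularity; see also \cite{SZ}.

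Marzuola, Metcalfe and Tataru \cite{MMT1} replaced the weights by a translation invariant condition. Let $1=\sum_{k\ge0}S_k$ be a Littlewood--Paley decomposition, let $\Q_k$ be the grid of dyadic cubes of side $2^k$, and set
\[
\|u\|_{l^1_kL^2}=\sum_{Q\in\Q_k}\|u\|_{L^2(Q)},\qquad
\|u\|_{l^1H^s}^2=\sum_{k\ge0}2^{2ks}\|S_ku\|_{l^1_kL^2}^2 .
\]
They proved small data well-posedness in $l^1H^s$ for $s>\frac d2+3$ in the case of \eqref{eq1}, and for $s>\frac d2+2$ in the case of \eqref{eq2}. With the same exponents, large nontrapping data were treated in \cite{MMT3} for elliptic metrics and by Pineau and Taylor \cite{PT} for indefinite ones. To our knowledge these exponents have not been lowered.

Better results are known for two subclasses. For semilinear equations with $d\ge2$, Bejenaru \cite{Bej} and Bejenaru and Tataru \cite{BT} reached $s>\frac d2+1$. For equations without quadratic terms, Ifrim and Tataru \cite{IT1,IT2} and Ifrim, Pineau and Tataru \cite{IPT} gained a derivative over the small data theorem of \cite{MMT2}. We prove that the semilinear exponent suffices for the general problem.

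\begin{thm}\label{t:small}
a) Let $s>\frac d2+2$. There is $\epsilon_0>0$ such that \eqref{eq1} is well-posed in $l^1H^s$ on the time interval $[0,1]$ for data with $\|u_0\|_{l^1H^s}\le\epsilon_0$.

b) For \eqref{eq2} this is true whenever $s>\frac d2+1$.
\end{thm}

Suppose next that $g$ is uniformly elliptic, so that $g_0=I$. Let $a(x,\xi)$ be the quadratic form given by $g$ evaluated on $u_0$. We call $u_0$ \emph{nontrapping} if every $C^1$ solution of Hamilton's equations for $a$ with $\xi\ne0$ satisfies $|x(t)|\to\infty$ as $t\to\pm\infty$. This is the definition in \cite{MMT3}. Here, however, the metric is only $C^{1,\alpha}$, and the solutions need not be unique.

\begin{thm}\label{t:large}
Let $g$ be uniformly elliptic.

a) Let $s>\frac d2+2$ and let $u_0\in l^1H^s$ be nontrapping. There is $T>0$ such that \eqref{eq1} is well-posed in $l^1H^s$ on $[0,T]$ for data in a neighborhood of $u_0$.

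b) For \eqref{eq2} this is true whenever $s>\frac d2+1$.
\end{thm}

For \eqref{eq2}, well-posedness means the following. For \eqref{eq1}, the same statements apply to $(u,\nabla u)$.
\begin{itemize}
\item There is a solution in the space $Z^s\subset L^\infty l^1H^s$ of Section~\ref{s:spaces}, and it is continuous in time with values in $l^1H^s$.
\item The solution is unique in $Z^s$, and it is the limit of the solutions with regularized data.
\item The solution map is continuous from $l^1H^s$ to $Z^s$. It is Lipschitz from $l^1H^r$ to $Z^r$ for a fixed $r\in(\frac d2,s-1)$.
\end{itemize}

Our last theorem concerns the hypotheses. We say that there is \emph{norm inflation at $u_0$ in $l^1H^s$} if, for each $\epsilon>0$, some Schwartz function within distance $\epsilon$ of $u_0$ in $l^1H^s$ is not the initial value of any solution $u\in C([0,\epsilon];H^s)$ with $\|u\|_{L^\infty H^s}\le\epsilon^{-1}$.

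\begin{thm}\label{t:ill}
a) For $d\ge2$ there is a uniformly elliptic system \eqref{eq1} with norm inflation at $0$ in $l^1H^s$ for all $2<s\le\frac d2+2$.

b) For $d\ge1$ there is a system \eqref{eq2} with $g=I$ and norm inflation at $0$ in $l^1H^s$ for all $1\le s\le\frac d2+1$. If $d\ge2$, then $F$ can be taken quadratic.

c) If $g_0$ is indefinite, there is a system with $g\equiv g_0$ and $F$ quadratic, and a datum $u_0\in C_c^\infty$, with norm inflation at $u_0$ in $l^1H^s$ for all $s\ge1$.
\end{thm}

Parts (a) and (b) show that the exponents in Theorems~\ref{t:small} and~\ref{t:large} cannot be lowered, even to the endpoint. The mechanism is Mizohata's, and the sharpness of $\frac d2+1$ for semilinear problems is already recorded in \cite{MMT1}.

Part (c) shows that ellipticity cannot be dropped from Theorem~\ref{t:large} for general systems. The large data theorem of \cite{PT} is formulated for systems. The integration by parts which removes the terms containing $\nabla\bar v$ from its energy estimate is valid for a single equation, but for a system it requires a symmetric coefficient matrix. By (c), some condition of this kind is needed.

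We leave two questions open: the optimal exponent for \eqref{eq1} when $d=1$, and large data at our regularity for a single equation with an indefinite metric.

The proof rests on one linear estimate. If $w$ is a wave with frequency near $\xi$ and $W\ge0$, then
\begin{equation}\label{idea}
\iint W|w|^2\,dx\,dt\lesssim\|w(0)\|_{L^2}^2\ \sup_\gamma\int W(t,\gamma(t))\,dt ,
\end{equation}
where $\gamma$ runs over all Lipschitz curves with velocity near $2g_0\xi$. With straight lines in place of curves, this has the shape of the Mizohata--Takeuchi conjecture, which is false in general \cite{Cairo}. With curves, it follows from the mass identity and only needs $g$ to be uniformly close to $g_0$. The norm defined by \eqref{idea} controls the energy, local smoothing and bilinear $L^2$ bounds at once. It also depends only on $|w|$, so it can be dualized and summed over cubes.

Several ingredients come from earlier work. Monotone multipliers are the classical route to local smoothing \cite{Doi}. The use of bilinear $L^2$ bounds derived from density--flux identities in quasilinear problems is due to Ifrim and Tataru \cite{IT1,IT2}, who also flatten the metric when $d=1$. Our $L^4$ bound is an interaction Morawetz estimate in the spirit of \cite{CKSTT,PV,IPT}. For large data we keep the division into incoming, compact and exterior regions from \cite{MMT3}, and the removal of conjugate terms from \cite{Ch,KPV}. We implement them by a defect measure argument as in \cite{Burq}. The escape function is built as in the converse Lyapunov theorems for continuous vector fields \cite{Kur}.

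Section~\ref{s:spaces} introduces the function spaces, and Section~\ref{s:mult} contains the nonlinear estimates. Section~\ref{s:LE} proves the linear estimate and the a priori bounds for small data. Section~\ref{s:large} extends these bounds to large data. Theorems~\ref{t:small} and~\ref{t:large} are proved in Section~\ref{s:proof}, and Theorem~\ref{t:ill} in Section~\ref{s:ill}.

\section{Function spaces and notations}\label{s:spaces}

Until Section~\ref{s:red} we consider \eqref{eq2}. We fix $s>\frac d2+1$ and
\[
\tfrac d2<r<s-1,\qquad 0<4\delta<\min(1,2r-d),\qquad N=s+2 .
\]
Space-time norms are taken over $[0,T]\times\R^d$ with $T\le1$. We write $A_g=\nabla\cdot g\nabla$, $D=-i\nabla$ and $B_R=\{|x|<R\}$.

\subsection{Frequency blocks}
The symbol of $S_k$ is supported in $2^{k-1}\le|\xi|\le2^{k+1}$, or in $|\xi|\le2$ if $k=0$. We put $u_{<k}=\sum_{j<k}S_ju$ and $u_{\ge k}=u-u_{<k}$. Fix a small $\eta=\eta(d)>0$ and split
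\[
S_k=\sum_{\theta\in\Theta_k}P_\theta,\qquad \#\Theta_k\lesssim1 .
\]
The symbol $p_\theta\ge0$ of $P_\theta$ is smooth on the scale $\lambda_\theta=2^k$ and is supported in a ball $B(\xi_\theta,\eta\lambda_\theta)$. A function is \emph{localized in $\theta$} if its spatial Fourier transform is supported in $B(\xi_\theta,2\eta\lambda_\theta)$.

For $Q\in\Q_j$ let $\chi_Q\gtrsim1_Q$ be the rescaled translate of a fixed Schwartz function, with $\widehat{\chi_Q}$ supported in $|\xi|\le\eta2^{-j}$ and $\sum_Q\chi_Q^2=1$. Thus $\chi_QP_\theta v$ is localized in $\theta$.

Let $U$ be a norm which is monotone in $|w|$ and invariant under spatial translations. We set $\|w\|_{l^1_jU}=\sum_{Q\in\Q_j}\|1_Qw\|_U$, and define $l^\infty_jU$ with a supremum. Replacing $1_Q$ by $\chi_Q$ gives equivalent norms. Convolution in $x$ with an $L^1$ kernel is bounded in all these spaces.

\subsection{The $X_\theta$ and $Y_\theta$ spaces}
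Let $V_\theta=2g_0\xi_\theta$. Let $\Gamma_\theta$ be the set of Lipschitz curves $\gamma:\R\to\R^d$ with $|\dot\gamma-V_\theta|\le\lambda_\theta/100$. For Borel functions $W$ and $w$ define
\[
\M_\theta(W)=\sup_{\gamma\in\Gamma_\theta}\int_0^T|W(t,\gamma(t))|\,dt,\qquad
\|w\|_{M_\theta}^2=\sup_{\M_\theta(W)\le1}\iint|W||w|^2,
\]
and
\[
\|w\|_{X_\theta}=\|w\|_{M_\theta}+\lambda_\theta^{-\frac{d-1}4-\delta}\|w\|_{L^4_{t,x}},\qquad
\|f\|_{Y_\theta}=\sup_{\|w\|_{X_\theta}\le1}\iint|f||w| .
\]
Let $\theta\in\Theta_k$. A curve in $\Gamma_\theta$ spends time $O(2^{j-k})$ in a cube of $\Q_j$. Taking $W=W(t)$ and $W=1_Q$, we see that $M_\theta$ controls the local energy norm of \cite{MMT1}:
\begin{equation}\label{LE}
\|w\|_{LE_k}:=\|w\|_{L^\infty L^2}+\sup_{j\ge0}\sup_{Q\in\Q_j}2^{\frac{k-j}2}\|1_Qw\|_{L^2_{t,x}}\lesssim\|w\|_{M_\theta}.
\end{equation}
By duality,
\begin{equation}\label{Ybd}
\|f\|_{Y_\theta}\le\|f\|_{L^1L^2},\qquad \|f\|_{l^1_kY_\theta}\lesssim2^{-\frac k2}\|\la x\ra^{d+1}f\|_{L^2_{t,x}} .
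\end{equation}

Coefficients will be measured by the translation invariant seminorms
\[
[W]_k=\sup\Big\{\iint|W||w|^2:\ \|w\|_{X_\theta}\le1,\ \theta\in\Theta_j,\ |j-k|\le2\Big\}.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{mult}
\|Wv\|_{l^1_kY_\theta}\lesssim[W]_k\|v\|_{l^1_jX_{\theta'}},\qquad\theta\in\Theta_k,\ \theta'\in\Theta_j,\ |j-k|\le2 .
\end{equation}
We also have $[W]_k\le\max_\theta\M_\theta(W)\le\|W\|_{L^\infty}$, and
\begin{equation}\label{Wbd}
[W]_k\lesssim2^{k(\frac{d-1}2+2\delta)}\|W\|_{L^2_{t,x}},\qquad[1_{B_R}]_k\lesssim R2^{-k}\quad(R\ge1).
\end{equation}

\subsection{The $\bX^\sigma$, $\bY^\sigma$ and $Z^\sigma$ spaces}
Set
\[
c_k(v)=\sum_{\theta\in\Theta_k}\|P_\theta v\|_{l^1_kX_\theta},\qquad
\|v\|_\sigma^2=\|v\|_{\bX^\sigma}^2=\sum_k2^{2k\sigma}c_k(v)^2 ,
\]
and define $\bY^\sigma$ in the same way from $Y_\theta$. Bernstein's inequality gives $\|S_kv\|_{L^\infty}\lesssim2^{kd/2}c_k(v)$, so $\bX^r\subset L^\infty$.

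For small data we take $Z^\sigma=\bX^\sigma$. For large data we fix $\zeta\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. With a radius $R$ chosen in Section~\ref{s:large}, we put $\chi^e=1-\zeta(x/R)$, $\chi^i=\zeta(x/4R)$ and
\[
\|v\|_{Z^\sigma}^2=\sum_k2^{2k\sigma}\nu_k(v)^2,\qquad
\nu_k(v)=c_k(\chi^ev)+\|S_k(\chi^iv)\|_{L^\infty L^2}+2^{\frac k2}\|S_k(\chi^iv)\|_{L^2_{t,x}} .
\]
The small data case corresponds to $\chi^e=1$, $\chi^i=0$. By \eqref{LE}, $Z^\sigma\subset L^\infty l^1H^\sigma\cap L^2H^{\sigma+1/2}_{loc}$. A solution is called \emph{regular} if it belongs to $Z^N$.

We use the following standard properties of $l^1H^\sigma$; see \cite{MMT1,MMT3}. The space $C_c^\infty$ is dense. Multiplication by $\zeta(x/R)$ is bounded uniformly in $R\ge1$. The algebra and Moser estimates hold for $\sigma>d/2$.

\subsection{Transversality}
Blocks $\theta,\theta'$ are \emph{transversal} if $|\xi_\theta-\xi_{\theta'}|\ge\frac1{20}\max(\lambda_\theta,\lambda_{\theta'})$. This is always so when $\lambda_\theta$ and $\lambda_{\theta'}$ differ by a factor of at least $8$.

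\begin{lemma}\label{l:bi}
Let $\theta,\theta'$ be transversal, let $\Lambda=\max(\lambda_\theta,\lambda_{\theta'})$, and let $v$ be localized in $\theta'$. Then
\[
\M_\theta(|v|^2)\lesssim\lambda_{\theta'}^{d-1}\Lambda^{-1}\|v\|_{X_{\theta'}}^2,\qquad
\|vw\|_{L^2_{t,x}}\lesssim\lambda_{\theta'}^{\frac{d-1}2}\Lambda^{-\frac12}\|v\|_{X_{\theta'}}\|w\|_{X_\theta}.
\]
\end{lemma}

\begin{proof}
Let $K(x)=\lambda_{\theta'}^d\la\lambda_{\theta'}x\ra^{-2}$. By frequency localization, $|v|^2\lesssim K*|v|^2$. For $\gamma\in\Gamma_\theta$ this gives
\[
\int|v(t,\gamma(t))|^2dt\lesssim\iint W|v|^2,\qquad W(t,x)=K(x-\gamma(t)).
\]
If $\gamma'\in\Gamma_{\theta'}$, the component of $\gamma'-\gamma$ in the direction $V_{\theta'}-V_\theta$ increases at a rate $\gtrsim\Lambda$. Hence $\M_{\theta'}(W)\lesssim\lambda_{\theta'}^{d-1}\Lambda^{-1}$, which proves the first bound. The second follows by using $|v|^2$ as a weight for $w$.
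\end{proof}

\section{Multilinear and nonlinear estimates}\label{s:mult}

Given functions $u,u'$, let $z=(u,\nabla u,u',\nabla u')$. By the fundamental theorem of calculus there are smooth functions $B,C$, with values in real linear maps and with $B(0)=0$, $C(0)=0$, such that
\[
F(u,\nabla u)-F(u',\nabla u')=B(z)(v,\nabla v),\qquad (g(u')-g(u))\nabla u'=C(z)v
\]
for $v=u-u'$. Moreover $C(z)=0$ when $u'=0$. Define the linear operator
\[
\cL_{u,u'}v=iv_t+A_{g(u)}v-B(z)(v,\nabla v)-\nabla\cdot(C(z)v).
\]
If $u$ and $u'$ solve \eqref{eq2}, then $\cL_{u,u'}(u-u')=0$. We treat bounds for solutions and for differences together, by always working in one of two cases:
\begin{itemize}
\item[(I)] $\sigma\in\{s,N\}$, $u'=0$, and $v$ is a real constant multiple of $u$;
\item[(II)] $\sigma=r$.
\end{itemize}
The purpose of this section is to prove the following.

\begin{prop}\label{p:para}
Let $\|u\|_{r+1}+\|u'\|_{r+1}\le\epsilon\le1$ and $g_k=g(u_{<k-5})$. In cases (I) and (II) we have, for $\theta\in\Theta_k$,
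\[
(i\p_t+A_{g_k})P_\theta v=P_\theta\cL_{u,u'}v+f_\theta,\qquad
\sum_k\sum_{\theta\in\Theta_k}2^{2k\sigma}\|f_\theta\|_{l^1_kY_\theta}^2\lesssim\epsilon^2\|v\|_\sigma^2 .
\]
\end{prop}

In the lemmas below $z$ is an arbitrary vector valued function, and $G$ is a smooth function with $G(0)=0$. The first lemma is Mizohata's condition.

\begin{lemma}\label{l:miz}
We have $[z_{<k-5}]_k\lesssim2^{-k}\|z\|_r$ and $[\,|z|^2]_k\lesssim2^{-k}\|z\|_r^2$.
\end{lemma}

\begin{proof}
Let $\theta$ be one of the blocks in the definition of $[\,\cdot\,]_k$, and let $\theta'\in\Theta_j$ with $j<k-5$. A curve $\gamma\in\Gamma_\theta$ spends time $O(2^{j-k})$ in each $Q\in\Q_j$. By Cauchy--Schwarz and Lemma~\ref{l:bi},
\[
\int|P_{\theta'}z(t,\gamma(t))|\,dt\lesssim\sum_{Q\in\Q_j}2^{\frac{j-k}2}\M_\theta(|\chi_QP_{\theta'}z|^2)^{\frac12}\lesssim2^{\frac{jd}2-k}c_j(z).
\]
Summing in $j$ gives the first bound. For the second, use $|z|^2\lesssim\|z\|_r|z_{<k-5}|+|z_{\ge k-5}|^2$. By \eqref{Wbd},
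\[
[\,|z_{\ge k-5}|^2]_k\lesssim2^{k(\frac{d-1}2+2\delta)}\|z_{\ge k-5}\|_{L^4}^2\lesssim2^{k(d-1+4\delta-2r)}\|z\|_r^2\le2^{-k}\|z\|_r^2 .\qedhere
\]
\end{proof}

For a function $a$ we write $a_k=\sum_{|l-k|\le3}\|S_la\|_{LE_l}$.

\begin{lemma}\label{l:moser}
If $\|z\|_{L^\infty}\lesssim1$, $\tau>0$ and $a=G(z)$, then $\sum_k2^{2k\tau}a_k^2\lesssim\|z\|_\tau^2$.
\end{lemma}

\begin{proof}
We use Meyer's expansion $G(z)=\sum_lm_lS_lz$, where $m_l=\int_0^1G'(z_{<l}+tS_lz)\,dt$ satisfies $|\p^\alpha m_l|\lesssim2^{l|\alpha|}$. By \eqref{LE}, $\|S_k(m_lS_lz)\|_{LE_k}\lesssim c_l(z)$ for $l\ge k-3$. For $l<k-3$ only the frequencies $\sim2^k$ of $m_l$ contribute, and we gain any power of $2^{l-k}$. Young's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{l:dyadic}
Let $\theta\in\Theta_k$ and $\theta'\in\Theta_j$. Suppose $\supp\hat v\subset\supp p_{\theta'}$ and $\|v\|_{l^1_jX_{\theta'}}\le1$. Then
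\begin{align}
\|P_\theta(av)\|_{l^1_kY_\theta}&\lesssim2^{\frac{jd}2-k}a_k,&&j\le k-3,\label{lh}\\
\|P_\theta(av)\|_{l^1_kY_\theta}&\lesssim2^{\frac{j(d-1)-k}2}a_j,&&j\ge k+3,\label{hl}\\
\|P_\theta(vS_lz)\|_{l^1_kY_\theta}&\lesssim2^{k(\frac d2-1)}c_l(z),&&|j-k|\le2,\ |l-k|\le5 .\label{bal}
\end{align}
These bounds remain true if either factor in the products is conjugated.
\end{lemma}

\begin{proof}
By duality we pair with a function $w$ satisfying $\supp\hat w\subset\supp p_\theta$ and $\|w\|_{l^\infty_kX_\theta}\le1$.

\emph{Low-high interactions.} In \eqref{lh} we may replace $a$ by $\tilde a=\sum_{|l-k|\le3}S_la$. For $Q\in\Q_j$ let $Q'\in\Q_k$ be the cube containing it. By Lemma~\ref{l:bi} the pairing is
\[
\lesssim\sum_{Q\in\Q_j}\|1_Q\tilde a\|_{L^2}\|(\chi_Qv)(1_{Q'}w)\|_{L^2}\lesssim2^{\frac{j-k}2}a_k\cdot2^{\frac{j(d-1)-k}2}.
\]

\emph{High-high interactions.} In \eqref{hl} we may replace $a$ by $\sum_{|l-j|\le3}S_la$, whose $L^2_{t,x}$ norm is at most $a_j$. For $Q'\in\Q_j$, Lemma~\ref{l:bi} gives
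\[
\|1_{Q'}vw\|_{L^2}^2\lesssim\sum_{Q\in\Q_k,\,Q\subset Q'}\|(1_{Q'}v)(\chi_Qw)\|_{L^2}^2\lesssim2^{(j-k)d}\,2^{k(d-1)-j}\|1_{Q'}v\|_{X_{\theta'}}^2 .
\]
Take square roots and sum over $Q'$.

\emph{Balanced interactions.} For $k\le5$, \eqref{bal} follows from \eqref{mult}. Otherwise split $S_lz$ into blocks and insert $1=\sum_{Q\in\Q_k}\chi_Q^2$. We obtain integrals of products of three functions $P_{\theta''}z$, $\chi_Qv$, $\chi_Qw$, possibly conjugated.

Let $\Lambda$ be the largest of the three dyadic frequencies. If the three block centers are within $\Lambda/20$ of each other, then all signed sums of frequencies have size at least $\Lambda/4$, and the integral vanishes. In the remaining case two of the blocks are transversal. We bound the product of the corresponding functions by Lemma~\ref{l:bi}, which gives the factor $2^{k(d/2-1)}$. The third function is put in $L^\infty L^2\subset L^2_{t,x}$. The sum over $Q$ is controlled by the $l^1$ norm of $v$.
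\end{proof}

\begin{lemma}\label{l:prod}
If $\|z\|_r\lesssim1$, then
\[
\|G(z)v\|_{\bY^{\tau+1}}\lesssim\|z\|_r\|v\|_\tau+\|z\|_\tau\|v\|_r\quad(\tau\ge r),\qquad
\|G(z)v\|_{\bY^r}\lesssim\|z\|_r\|v\|_{r-1}.
\]
\end{lemma}

\begin{proof}
Let $a=G(z)$, and let $\tau\ge r$ or $\tau=r-1$. We estimate $2^{k(\tau+1)}\|P_\theta(aS_jv)\|_{l^1_kY_\theta}$ for $\theta\in\Theta_k$.

For $|j-k|\le2$ write $a=G'(0)z+O(|z|^2)$. The frequencies $z_{\ge k+6}$ do not contribute to the linear term. So \eqref{mult}, Lemma~\ref{l:miz} and \eqref{bal} give the bound $\|z\|_r2^{j\tau}c_j(v)$.

For $j\ge k+3$, \eqref{hl} and Lemma~\ref{l:moser} give the bound
\[
\|z\|_r\,2^{(k-j)(\tau+\frac12)}2^{j(\frac d2-r)}\,2^{j\tau}c_j(v).
\]
This is summable because $\tau+\frac12>0$.

By \eqref{lh}, the terms with $j\le k-3$ add up to $O\big(2^{k\tau}a_k\sum_{j<k}2^{jd/2}c_j(v)\big)$. The last sum is $O(\|v\|_r)$, and it is also $O(2^k\|v\|_{r-1})$. We conclude with Lemma~\ref{l:moser}.
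\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:para}]
In case (I) we have
\begin{equation}\label{swap}
\|u\|_\sigma\|v\|_{r+1}=\|u\|_{r+1}\|v\|_\sigma .
\end{equation}
Hence in both cases Lemma~\ref{l:prod} bounds $B(z)(v,\nabla v)+\nabla\cdot(C(z)v)$ in $\bY^\sigma$ by $O(\epsilon\|v\|_\sigma)$. For the metric, let $v^\flat=\sum_{|j-k|\le2}S_jv$ and $a=g(u)-g_0$. Then
\[
P_\theta A_{g(u)}v-A_{g_k}P_\theta v=P_\theta A_a(v-v^\flat)+P_\theta A_{g(u)-g_k}v^\flat+\nabla\cdot[P_\theta,g_k]\nabla v^\flat .
\]

By \eqref{lh} and \eqref{hl}, $2^{k\sigma}$ times the $l^1_kY_\theta$ norm of the first term is
\[
\lesssim2^{k\sigma}a_k\sum_{j<k}2^{j(\frac d2+1)}c_j(v)+\epsilon\sum_{j>k}2^{(k-j)(\sigma+\frac12)}2^{j\sigma}c_j(v).
\]
The first sum is $O(\|v\|_{r+1})$ in case (I) and $O(2^k\|v\|_r)$ in case (II). Lemma~\ref{l:moser} and \eqref{swap} give the required square summation.

For the second term, $\|u_{\ge k-5}\|_{L^\infty}\lesssim\epsilon2^{-k}$ implies
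\[
g(u)-g_k=g'(0)u_{\ge k-5}+O\big(2^{-k}|u_{<k-5}|+\epsilon2^{-2k}\big).
\]
The linear part is estimated by \eqref{bal}, and the remainder by \eqref{mult} and Lemma~\ref{l:miz}. Each gains the factor $\epsilon2^{-2k}$, which compensates for the two derivatives.

For the third term, let $K_\theta$ be the kernel of $P_\theta$. Then
\[
|[P_\theta,g_k]y(x)|\le\int_0^1\!\!\int|h||K_\theta(h)|\,|\nabla g_k(x-th)|\,|y(x-h)|\,dh\,dt .
\]
Since $|\nabla g_k|\lesssim|\nabla u_{<k-5}|$, Lemma~\ref{l:miz} gives $[\nabla g_k]_k\lesssim\epsilon2^{-k}$. By the Leibniz rule, \eqref{mult} and translation invariance, the third term is $O(\epsilon\sum_{|j-k|\le2}c_j(v))$ in $l^1_kY_\theta$.
\end{proof}

\section{Local smoothing estimates}\label{s:LE}

\subsection{The estimate for one block}

\begin{prop}\label{p:block}
There is $\eta_0=\eta_0(d,\delta)>0$ with the following property. Let $\theta\in\Theta_k$ and $\lambda=2^k$. Let $g(t,x)$ be a real symmetric Lipschitz matrix with
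\[
\|g-g_0\|_{L^\infty}\le\eta_0,\qquad T\|\nabla g\|_{L^\infty}\le1 .
\]
If $T\lambda>1$, assume in addition that $[\nabla g]_k\le\lambda^{\delta-1}$ and, when $d=1$, that
\begin{equation}\label{gt}
g_t=\p_xh_1+h_2,\qquad[h_1]_k+[h_2]_k+[h_1g_x]_k\le\lambda^{\delta-1},
\end{equation}
with $h_1,h_2$ real and bounded. Let $w\in W^{1,1}([0,T];l^1_kL^2)$ satisfy $\supp\hat w\subset\supp p_\theta$ and $(i\p_t+A_g)w=f$. Then
\begin{equation}\label{block}
\|w\|_{l^1_kX_\theta}\lesssim\|w(0)\|_{l^1_kL^2}+\|f\|_{l^1_kY_\theta}.
\end{equation}
\end{prop}

\begin{proof}
We may take $w$ scalar. In Steps 1--3 we assume that $w$ is localized in $\theta$ and rapidly decreasing in $x$, and we prove
\begin{equation}\label{block0}
\|w\|_{X_\theta}\lesssim\|w(0)\|_{L^2}+\|f\|_{Y_\theta}.
\end{equation}

\emph{Step 1. The $M_\theta$ norm.} For bounded Lipschitz $m(t,x)$ we have the mass identity
\begin{equation}\label{mass}
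\frac d{dt}\int m|w|^2=\int m_t|w|^2+2\nabla m\cdot g\Re(\bar wDw)+2m\Im(\bar wf)\,dx .
\end{equation}
With $m=1$ it gives $\|w\|_{L^\infty L^2}^2\le\|w(0)\|_{L^2}^2+2\|fw\|_{L^1}$.

Call $m$ admissible if $0\le m\le1$ and $\dot m:=m_t+V_\theta\cdot\nabla m\ge\frac\lambda{100}|\nabla m|$ almost everywhere. Let
\[
\mathcal N(w)^2=\sup_{m\text{ admissible}}\iint\dot m|w|^2 .
\]
This norm is monotone in $|w|$ and translation invariant. It is finite for our $w$, as one sees by integrating by parts.

Put $E=2gDw-V_\theta w=2g_0(D-\xi_\theta)w+2(g-g_0)Dw$. On functions localized in $\theta$, the operator $D-\xi_\theta$ is convolution with a kernel of $L^1$ norm $O(\eta\lambda)$. So if $\eta$ and $\eta_0$ are small, then $\mathcal N(E)\le\frac\lambda{200}\mathcal N(w)$. For admissible $m$, \eqref{mass} yields
\[
\iint\dot m|w|^2\le\|w(T)\|_{L^2}^2+2\|fw\|_{L^1}+\frac{100}\lambda\iint\dot m|w||E| .
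\]
The last term is at most $\frac12\mathcal N(w)^2$. Hence $\mathcal N(w)^2\lesssim\|w(0)\|_{L^2}^2+\|fw\|_{L^1}$.

We claim that $\|w\|_{M_\theta}\le\mathcal N(w)$. Let $W\ge0$ with $\M_\theta(W)\le1$. Truncation and mollification do not increase $\M_\theta$, so by Fatou's lemma we may assume $W\in C_c^\infty$. Define
\[
m(t,x)=\sup\Big\{\int_0^tW(t',\gamma(t'))\,dt':\ \gamma\in\Gamma_\theta,\ \gamma(t)=x\Big\}.
\]
Then $0\le m\le1$. Translating and extending curves shows that $m$ is Lipschitz. Extending a curve by a straight segment also shows that $m_t+V\cdot\nabla m\ge W$ for all $V$ with $|V-V_\theta|\le\lambda/100$. Thus $m$ is admissible and $\dot m\ge W$, which proves the claim. We conclude that
\begin{equation}\label{Mbd}
\|w\|_{M_\theta}^2\lesssim\|w(0)\|_{L^2}^2+\|f\|_{Y_\theta}\|w\|_{X_\theta}.
\end{equation}

If $T\lambda\lesssim1$, Bernstein's inequality gives $\|w\|_{L^4}^4\lesssim\lambda^{d-1}\|w\|_{L^\infty L^2}^4$, and \eqref{block0} follows. Otherwise $\lambda$ is large. We will then show that
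\begin{equation}\label{L4}
\|w\|_{L^4}^4\lesssim\lambda^{d-1+3\delta}\cE,\qquad\cE=\|w\|_{X_\theta}^3\big(\|w\|_{X_\theta}+\|f\|_{Y_\theta}\big).
\end{equation}
The definition of $X_\theta$ leaves a factor $\lambda^{-\delta}$ to spare, so \eqref{Mbd} and \eqref{L4} imply \eqref{block0}.

\emph{Step 2. The $L^4$ norm for $d\ge2$.} The function $\Psi(x,y)=w(x)\bar w(y)$ solves
\[
(i\p_t+A_{g(x)}-A_{g(y)})\Psi=\Phi:=f(x)\bar w(y)-w(x)\bar f(y).
\]
Let $\mathcal D=\nabla_x+\nabla_y$ and
\[
\varpi(h)=\lambda\la\lambda h\ra^{\frac\delta2-1},\qquad b(h)=\zeta(h/\lambda)\,\varpi(h)\,g_0h .
\]
Then $|b|\lesssim\lambda^\delta$ and $|\nabla b|\lesssim\lambda^\delta\min(\lambda,|h|^{-1})$. For $|h|\le\lambda$ the matrix $\nabla(\varpi h)$ is symmetric, with eigenvalues in $[\frac\delta2\varpi,\varpi]$.

The vector field $b(x-y)\cdot\mathcal D$ is divergence free. For $I(t)=\Im\iint\bar\Psi\,b(x-y)\cdot\mathcal D\Psi\,dx\,dy$, integration by parts therefore gives
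\begin{align*}
I'={}&2\Re\iint\p_jb^l\,\mathcal D_l\Psi\,\big(g^{jn}(x)\p_{x_n}+g^{jn}(y)\p_{y_n}\big)\bar\Psi\\
&+O\Big(\iint|b|\big(|\nabla g(x)|+|\nabla g(y)|\big)|\nabla\Psi|^2+|b||\Phi||\nabla\Psi|\Big).
\end{align*}
We have $|I|\lesssim\lambda^{1+\delta}\cE$, and the time integral of the second line is $O(\lambda^{1+2\delta}\cE)$.

In the first line, the region $|x-y|\ge\lambda$ contributes $O(\lambda^{1+\delta}\cE)$. In the region $|x-y|\le\lambda$ we replace $g(y)$ by $g(x)$. To estimate the error, let $W_\rho(x)$ be the mean of $|\nabla g|$ over $B(x,\rho)$, so that $[W_\rho]_k\le\lambda^{\delta-1}$. Poincar\'e's inequality and telescoping give, with $\rho$ dyadic,
\[
|g(x)-g(y)|\lesssim\sum_{\rho\le4|x-y|}\rho\,\big(W_\rho(x)+W_\rho(y)\big).
\]
Consequently
\[
|\nabla b(x-y)||g(x)-g(y)|\lesssim\lambda^\delta\sum_{\rho\le4\lambda}\min(\lambda\rho,1)\big(W_\rho(x)+W_\rho(y)\big),
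\]
and the error is $O(\lambda^{1+2\delta}\log\lambda\cdot\cE)$.

The remaining integrand is $2\Re\,\nabla(\varpi h)\,g_0\mathcal D\Psi\cdot g(x)\mathcal D\bar\Psi$, where $h=x-y$. It is at least $\frac\delta2\varpi|\mathcal D\Psi|^2$ if $\eta_0\ll\delta$. Thus
\[
\int_0^T\!\!\iint_{|x-y|\le\lambda}\varpi(x-y)|\mathcal D\Psi|^2\lesssim\lambda^{1+3\delta}\cE .
\]
As a function of $h$, $\mathcal D\Psi(y+h,y)$ has frequencies $O(\lambda)$, and its value at $h=0$ is $\nabla|w|^2(y)$. Hence
\[
|\nabla|w|^2(y)|^2\lesssim\int\lambda^d\la\lambda h\ra^{-2d-2}|\mathcal D\Psi(y+h,y)|^2dh,
\]
and so $\|\nabla|w|^2\|_{L^2_{t,x}}^2\lesssim\lambda^{d+3\delta}\cE$. We use this for the frequencies of $|w|^2$ above $\lambda^{1/2}$, and Bernstein's inequality from $L^1_x$ for the rest. The result is $\|w\|_{L^4}^4\lesssim(\lambda^{d-1+3\delta}+\lambda^{d/2})\cE$, which is \eqref{L4} because $d\ge2$.

\emph{Step 3. The $L^4$ norm for $d=1$.} Let $y=\int_0^xg^{-1/2}$ and $\tilde w(t,y)=w(t,x)$. By \eqref{gt}, $y_t=c-\frac12g^{-3/2}h_1$, where $c$ is real and $|c_x|\lesssim|h_2|+|h_1g_x|$. The equation becomes
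\[
i(\p_t+c\p_y)\tilde w+\tilde w_{yy}=\tilde f,\qquad|\tilde f|\lesssim|f|+(|g_x|+|h_1|)|w_x| .
\]
Let $\Psi=\tilde w(y_1)\overline{\tilde w(y_2)}$, $\mathcal D=\p_{y_1}+\p_{y_2}$ and $\mathcal K=\mathcal D(1-\mathcal D^2)^{-1}$. The operator $\mathcal K$ integrates the translates $\Psi(y_1-h,y_2-h)$ against a kernel bounded by $e^{-|h|}$. So
\[
I(t)=\Im\iint\sgn(y_1-y_2)\,\bar\Psi\,\mathcal K\Psi\,dy_1dy_2
\]
is $O(\|w\|_{L^2}^4)$.

To compute $I'$, take the Fourier transform in $(y_1+y_2)/2$, with dual variable $\xi$. Then $i(\p_{y_1}^2-\p_{y_2}^2)$ generates transport in $y_1-y_2$ with velocity $2\xi$, and $\mathcal K$ becomes $i\xi/(1+\xi^2)$. The contribution of this operator to $I'$ is therefore $4\|\p_y\la D_y\ra^{-1}|\tilde w|^2\|_{L^2}^2$.

The vector field $\mathcal T=c(y_1)\p_{y_1}+c(y_2)\p_{y_2}$ is tangent to the diagonal. Its contribution is
\[
-\Im\iint\sgn(y_1-y_2)\,\bar\Psi\,\big([\mathcal K,\mathcal T]-(\operatorname{div}\mathcal T)\mathcal K\big)\Psi .
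\]
Write $\mathcal Av=e^{-|x|/4}*|v|$. We use $|c(y-h)-c(y)|\le\int_{|y'-y|\le|h|}|c_y|\,dy'$, and Cauchy--Schwarz in the variable which does not appear in $c$ or $\tilde f$. The contributions of $\mathcal T$ and $\tilde f$ are then
\[
\lesssim\|w\|_{L^2}^2\int(\mathcal Ac_x)(\mathcal Aw_x)|w|+|c_x||w|\mathcal Aw+|\tilde f|\mathcal Aw\,dx .
\]
By translation invariance and the hypotheses, the time integral of this is $O(\lambda^\delta\cE)$. The frequencies of $|\tilde w|^2$ below $1$ are controlled by its $L^1$ norm, so \eqref{L4} follows.

\emph{Step 4. Summation over cubes.} Apply \eqref{block0} to $\chi_Qw$ for $Q\in\Q_{k+\ell}$, and sum over $Q$. Since $T\|\nabla g\|_{L^\infty}\le1$,
\[
\sum_Q\|[A_g,\chi_Q]w\|_{L^1L^2}\lesssim2^{-\ell}\|w\|_{l^1_{k+\ell}L^\infty L^2},
\]
uniformly in $\ell$. This term is absorbed once $\ell$ is a large constant, and we obtain \eqref{block}.
\end{proof}

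\begin{rem}\label{r:visc}
For $d\ge2$, \eqref{block} also holds for $i\p_t+i\nu\Delta^2+A_g$, uniformly in $\nu\in(0,1]$. Indeed, \eqref{mass} with $m=1$ now also bounds $\nu\lambda^4\|w\|_{L^2_{t,x}}^2$ by the right side of \eqref{Mbd}. This controls the new term in Step 1, where it enters through $\nu\|w\Delta^2w\|_{L^1}$. It also controls the new terms in Step 2, which are $O(\lambda^{1+\delta}\nu\lambda^4\|w\|_{L^2_{t,x}}^2\|w\|_{L^\infty L^2}^2)$. Hence $\nu^{1/2}\lambda^2\|w\|_{L^2_{t,x}}$ can be added to the left side of \eqref{block0}. In Step 4 this absorbs the commutators $\nu[\Delta^2,\chi_Q]w$.
\end{rem}

\subsection{A priori bounds for small data}
The bounds that we need, for both small and large data, are
\begin{align}
\|u\|_{Z^\sigma}&\le C\|u(0)\|_{l^1H^\sigma},\qquad\sigma\in\{s,N\},\label{ap1}\\
\|u-u'\|_{Z^r}&\le C\|u(0)-u'(0)\|_{l^1H^r}.\label{ap2}
\end{align}

\begin{prop}\label{p:small}
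Let $Z^\sigma=\bX^\sigma$. There is $\epsilon_1>0$ such that \eqref{ap1} and \eqref{ap2} hold whenever $u$ is a regular solution, $u'\in Z^s$ is a solution, and $\|u\|_{r+1},\|u'\|_{r+1}\le\epsilon_1$.
\end{prop}

\begin{proof}
We check that $g_k=g(u_{<k-5})$ satisfies the hypotheses of Proposition~\ref{p:block}. The bounds on $g_k-g_0$ and $\nabla g_k$ follow from Bernstein's inequality and Lemma~\ref{l:miz}. For $d=1$ the equation gives
\begin{equation}\label{ut}
u_t=\p_xH_1+H_2,\qquad H_1=iu_x+O(|z|^2),\quad H_2=O(|z|^2),\quad z=(u,u_x).
\end{equation}
By Lemma~\ref{l:miz}, $[(H_j)_{<k-5}]_k\lesssim\epsilon_12^{-k}$. Hence \eqref{gt} holds with
\[
h_1=g'(u_{<k-5})(H_1)_{<k-5},\qquad h_2=g'(u_{<k-5})(H_2)_{<k-5}-\p_x\big(g'(u_{<k-5})\big)(H_1)_{<k-5}.
\]
Now apply Propositions~\ref{p:para} and~\ref{p:block} to $v=u$ in case (I) and to $v=u-u'$ in case (II). They give $\|v\|_\sigma\lesssim\|v(0)\|_{l^1H^\sigma}+\epsilon_1\|v\|_\sigma$, and the last term is absorbed.
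\end{proof}

\subsection{Short time intervals}
Proposition~\ref{p:block} with $g=g_0$, together with \eqref{Ybd}, shows that
\begin{equation}\label{crude}
\|y\|_{Z^\sigma}\lesssim\|y(0)\|_{l^1H^\sigma}+\|y_t\|_{L^1l^1H^\sigma}+T^{\frac12}\|y\|_{L^\infty l^1H^{\sigma+2}} .
\end{equation}
The corresponding bound holds for each dyadic piece. With $\bX^\sigma$ in place of $Z^\sigma$, the constant does not depend on $R$. In the next lemma and in Section~\ref{s:large}, functions of $x$ are regarded as constant in time.

\begin{lemma}\label{l:short}
There is $C_1$ with the following property. Given $\phi\in C_c^\infty$ and $M,\epsilon>0$, there is $T_0>0$ such that every solution on $[0,T]$, $T\le T_0$, with $\|u\|_{Z^s}\le M$ satisfies
\[
\|u-\phi\|_{Z^{r+1}}\le C_1\|u(0)-\phi\|_{l^1H^{r+1}}+\epsilon .
\]
\end{lemma}

\begin{proof}
The pieces with $k>k_0$ contribute $O\big((M+C_\phi)2^{-k_0(s-r-1)}\big)$, which is less than $\epsilon/2$ for large $k_0$. For $k\le k_0$ we use the dyadic form of \eqref{crude}. We have $u_t=\nabla\cdot H_1+H_2$ with $|H_j|\le C(M)(|u|+|\nabla u|)$, and $l^1H^r\subset l^1_0L^2$. Hence the last two terms in \eqref{crude} are at most $C(M,k_0,\phi)T^{1/2}$.
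\end{proof}

\section{A priori bounds for large data}\label{s:large}

In this section $g$ is uniformly elliptic, and $u_0\in l^1H^s$ is a fixed nontrapping datum. Let $\epsilon_2>0$ be a small constant, independent of $u_0$. We choose $R$ so that
\[
\|\chi^eu_0\|_{l^1H^{r+1}}\le\epsilon_2,\qquad|u_0|\le\epsilon_2\ \text{ outside }B_{R/4}.
\]
Choose $\phi_j\in C_c^\infty$ with $\|\phi_j-u_0\|_{l^1H^{r+1}}\le2^{-j}/(4C_1)$. Let $\cU_n$ be the set of solutions $u\in Z^s$, defined on an interval $[0,T]$ with $T\le1/n$, such that
\[
\|u-\phi_j\|_{Z^{r+1}}\le2^{-j},\qquad1\le j\le n .
\]
By Lemma~\ref{l:short}, for all $n$ and $M$ there is $T(n,M)>0$ such that, for solutions $u$,
\begin{equation}\label{inU}
\|u(0)-u_0\|_{l^1H^{r+1}}\le\frac{2^{-n}}{4C_1},\quad\|u\|_{Z^s}\le M,\quad T\le T(n,M)\quad\Longrightarrow\quad u\in\cU_n .
\end{equation}

\begin{prop}\label{p:large}
Let $u_0\ne0$. There are $n$ and $C$ such that \eqref{ap1} and \eqref{ap2} hold for all $u,u'\in\cU_n$ with $u$ regular.
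\end{prop}

The constant $C$ does not depend on the $Z^s$ norms of $u$ and $u'$. This is what will close the bootstrap.

\subsection{The Hamilton flow}
Let $\beta=|u_0|+|\nabla u_0|$ and $a(x,\xi)=g(u_0(x))\xi\cdot\xi$. On $\R^d\times S^{d-1}$ consider the continuous vector field
\[
\cH(x,\omega)=\big(\nabla_\xi a,\ -\nabla_xa+(\omega\cdot\nabla_xa)\omega\big)\big|_{\xi=\omega}.
\]
Its integral curves are the projected and reparametrized bicharacteristics.

\begin{lemma}\label{l:flow}
For each large $L$ there is $K_L$ such that every integral curve $(x,\omega)$ on $[0,\tau]$ with $|x(\tau)|\le L$ satisfies
\[
\int_0^\tau(\beta+1_{B_L})(x(t))\,dt\le K_L,\qquad x\cdot\omega\le-\tfrac34|x|\ \text{ whenever }|x|\ge10L .
\]
Moreover, all data close to $u_0$ in $l^1H^{r+1}$ are nontrapping.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector. Bernstein's inequality on hyperplanes and Cauchy--Schwarz on each cube give
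\[
\int_\R\sup_{x\cdot e=y}|z(x)|\,dy\lesssim\sum_j2^{\frac{jd}2}\|S_jz\|_{l^1_jL^2}\lesssim\|z\|_{l^1H^r}.
\]
We apply this to $u_0$ and $\nabla u_0$, cut off to $|x|>L/2$. It shows that $\int\beta\,dt$ is small along any arc outside $B_L$ on which $\dot x\cdot e\ge1$.

We have $|\dot\omega|+|\dot x-2\omega|\lesssim\beta$. So by a continuity argument, any arc of an integral curve outside $B_L$ satisfies $\int\beta\,dt\le1$ and $|\dot x(t)-2\omega(t')|\le\frac1{10}$ for all $t,t'$ on the arc. Consequently a point with $|x|\ge10L$ satisfies $x\cdot\omega\le-\frac34|x|$ if the curve meets $\bar B_L$ later. It satisfies $x\cdot\omega\ge\frac34|x|$ if the curve met $\bar B_L$ earlier. In particular the curve stays in $B_{10L}$ between any two visits to $\bar B_L$.

The arcs contained in $\bar B_{10L}$ have bounded duration, since otherwise the Arzel\`a--Ascoli theorem would produce a trapped curve. This proves the two bounds.

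The same $L$ works for all data near $u_0$. For such data, a curve which does not escape as $t\to+\infty$ eventually remains in $B_{10L}$. If there were such curves for a sequence of data tending to $u_0$, a limit of them would be trapped for $u_0$. The case $t\to-\infty$ is symmetric.
\end{proof}

\subsection{The defect measure}
Suppose that Proposition~\ref{p:large} fails. Then, in one of the cases (I) and (II), there are $u_n\in\cU_n$, $u_n'$ and $v_n$ on intervals $[0,T_n]$ with
\begin{equation}\label{contra}
\cL_{u_n,u_n'}v_n=0,\qquad\|v_n\|_{Z^\sigma}=1,\qquad\|v_n(0)\|_{l^1H^\sigma}\to0 .
\end{equation}
In case (I), $v_n=u_n/\|u_n\|_{Z^\sigma}$, and $\|u_n\|_{Z^\sigma}\to\infty$ because $u_0\ne0$. In case (II), $u_n'\in\cU_n$ and $v_n$ is a multiple of $u_n-u_n'$. We omit the index $n$ when possible, and $o(1)$ refers to $n\to\infty$.

By \eqref{crude} and the definition of $\cU_n$, the sequence $u_n$ is bounded in $Z^{r+1}$ and tends to $u_0$ in $L^\infty l^1H^{r+1}$. For large $n$ it satisfies $\|\chi^eu_n\|_{r+1}\lesssim\epsilon_2$. The same holds for $u_n'$ in case (II). The equation bounds $v_t$ in $L^\infty H^{\sigma-2}$. By interpolation, for all $\sigma'<\sigma$,
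\begin{equation}\label{lower}
v\to0\quad\text{in }L^\infty H^{\sigma'}\cap L^2H^{\sigma'+1/2}_{loc}.
\end{equation}

We now pass to a subsequence and use the construction of G\'erard and Tartar \cite{Ger,Tar}, which rests on G\aa rding's inequality. It gives a Radon measure $\boldsymbol\mu$ on $\R^d\times S^{d-1}$, with values in nonnegative Hermitian matrices, such that
\[
\int_0^{T_n}\la Pv,v\ra\,dt\to\int\tr(p\,d\boldsymbol\mu)
\]
for every classical pseudodifferential operator $P$ of order $2\sigma+1$ with compactly supported kernel and principal symbol $p$. Let $\mu=\tr\boldsymbol\mu$. Our main task is to prove that $\mu=0$.

We recall the facts that we need from the paradifferential calculus \cite{Bony,Met,Tay}. Fix $0<\alpha<\min(\frac12,r-\frac d2)$. For $\tau>0$ and $l=0,1$,
\begin{align}
\|h\nabla^ly-T_h\nabla^ly\|_{H^\tau}&\lesssim\|h\|_{H^{\tau+l}}\|y\|_{L^\infty},\label{pd1}\\
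\|hy-T_hy-T_yh\|_{H^{\tau+\alpha}}&\lesssim\|h\|_{H^\tau}\|y\|_{C^\alpha},\label{pd2}\\
\|G(z)-T_{G'(z)}z\|_{H^{\tau+\alpha}}&\le C(\|z\|_{C^\alpha})\|z\|_{H^\tau}\qquad(G(0)=0).\label{pd3}
\end{align}
The norm of $T_p$ is controlled by the supremum of finitely many normalized $\xi$ derivatives of $p$. For symbols of class $C^\varrho$ in $x$, the usual expansions of products and adjoints hold, with an error of order $\varrho$ less than the leading term.

Let $B$ be a ball. Multiply $u$, $u'$ and $v$ by a cutoff equal to $1$ near $\bar B$, without changing notation. Then, on $B$,
\begin{equation}\label{paraeq}
iv_t+Av=T_b\cdot\nabla v+T_{\tilde b}\cdot\nabla\bar v+f,\qquad A=\nabla\cdot T_{g(u)}\nabla,\qquad\|f\|_{L^2H^{\sigma-1/2}}\to0 .
\end{equation}
Here $b$ and $\tilde b$ are smooth matrix valued functions of $z$ which vanish at $0$. They are bounded in $L^\infty C^\alpha$, and they converge uniformly to functions of $x$ which are $O(\beta)$ on $B$.

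In case (I), \eqref{paraeq} follows by applying \eqref{pd2} to $(g(u)-I)\nabla u$ and \eqref{pd3} to $g(u)-I$ and $F$. The errors are $O(\|v\|_{H^{\sigma+1/2-\alpha}})$ in $H^{\sigma-1/2}$. In case (II) it follows from \eqref{pd1}, and there are additional errors
\[
O\big((\|u\|_{H^{r+3/2}}+\|u'\|_{H^{r+3/2}})\|v\|_{L^\infty}\big).
\]
All these errors tend to zero in $L^2_t$ by \eqref{lower}.

\begin{lemma}\label{l:prop}
There is $C_0$ such that $\int(\cH q+C_0\beta q)\,d\mu\ge0$ for all $0\le q\in C_c^\infty(\R^d\times S^{d-1})$.
\end{lemma}

\begin{proof}
Choose $B$ containing the spatial support of $q$. All test operators below have kernels compactly supported in $B\times B$. By \eqref{lower}, terms of order less than $2\sigma+1$ do not contribute in the limit.

We first dispose of the conjugate term. Let $P$ have order $2\sigma-1$ and principal symbol $p$. Since $A$ is a real operator, \eqref{paraeq} gives
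\[
\frac d{dt}\la P\bar v,v\ra=-i\la(PA+A^*P)\bar v,v\ra+\text{lower order terms}.
\]
The boundary terms tend to zero by \eqref{lower}. Hence $\int\la T_{ap}\bar v,v\ra\,dt\to0$. Because $a$ is elliptic, the symbols $ap$ approximate every homogeneous symbol of order $2\sigma+1$ which is continuous in $x$ and compactly supported in $B$. The same limit therefore holds for all such symbols.

Now let $P$ be self-adjoint, with scalar principal symbol $\tilde q=q(x,\xi/|\xi|)|\xi|^{2\sigma}$. Since $g(u)$ is real and bounded in $C^{1,\alpha}$, the operator $A-A^*$ has order $1-\alpha$. Similarly, $i[P,A]$ agrees with the paradifferential operator with symbol $\{g(u)\xi\cdot\xi,\tilde q\}$ up to order $2\sigma+1-\alpha$. This symbol converges uniformly to $\{a,\tilde q\}$, which equals $\cH q+O(\beta q)$ on $|\xi|=1$.

Differentiate $\la Pv,v\ra$ using \eqref{paraeq}, integrate in time, and let $n\to\infty$. The term with $b$ contributes $O(\int\beta q\,d\mu)$, and the term with $\tilde b$ contributes nothing. Finally $\la Pv,v\ra\to0$ at $t=0$ by \eqref{contra}, while $\la Pv,v\ra\ge-o(1)$ at $t=T_n$ by G\aa rding's inequality and \eqref{lower}.
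\end{proof}

\subsection{Incoming waves}
Let $\cI_\rho=\{(x,\omega):\rho\le|x|\le2\rho,\ x\cdot\omega\le-\frac12|x|\}$.

\begin{lemma}\label{l:in}
We have $\rho^{-1}\mu(\cI_\rho)\to0$ as $\rho\to\infty$.
\end{lemma}

\begin{proof}
Fix $j$ and put $\tilde u=\chi^e(u-\phi_j)$. In case (I) put $\tilde u'=0$ and $\tilde v=\tilde u/\|u\|_{Z^\sigma}$. In case (II) put $\tilde u'=\chi^e(u'-\phi_j)$ and $\tilde v=\chi^ev$. For large $n$,
\[
\|\tilde u\|_{r+1}+\|\tilde u'\|_{r+1}\lesssim2^{-j},\qquad\|\tilde v\|_\sigma\le2,
\]
and $\tilde v(0)\to0$ in $H^\sigma$. Outside a ball $B_{\rho_j}$ these functions agree with $u,u',v$. So $\tilde f=\cL_{\tilde u,\tilde u'}\tilde v$ is supported in $\bar B_{\rho_j}$, and it is bounded in $L^\infty H^{\sigma-2}$. By Proposition~\ref{p:para}, $w=P_\theta\tilde v$ solves
\[
(i\p_t+A_{g_k})w=P_\theta\tilde f+f_\theta,\qquad\sum\lambda_\theta^{2\sigma}\|f_\theta\|_{Y_\theta}^2\lesssim2^{-2j},\qquad|g_k-I|\lesssim2^{-j}.
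\]

Let $\rho\ge16\rho_j$, and take a real $\kappa\in C_c^\infty(-4,-\frac18)$ equal to $1$ on $[-3,-\frac14]$. For $\lambda_\theta\ge2$ set
\[
e_\theta=\xi_\theta/|\xi_\theta|,\qquad\kappa_\theta=\kappa(x\cdot e_\theta/\rho),\qquad m=\int_{x\cdot e_\theta/\rho}^\infty\kappa^2 .
\]
Then $\nabla m=-\rho^{-1}\kappa_\theta^2e_\theta$ and $\M_\theta(\nabla m)\lesssim\lambda_\theta^{-1}$. The identity \eqref{mass} gives
\[
\frac1\rho\int_0^{T_n}\la e_\theta\cdot D(\kappa_\theta w),\kappa_\theta w\ra\,dt
\lesssim\|w(0)\|_{L^2}^2+\big(2^{-j}\|w\|_{X_\theta}+\|f_\theta\|_{Y_\theta}+\|mP_\theta\tilde f\|_{L^1L^2}\big)\|w\|_{X_\theta}.
\]
By frequency localization, the integrand on the left is at least $\frac14\lambda_\theta\|\kappa_\theta w\|_{L^2}^2-C\|w\|_{L^2}^2$. The supports of $m$ and $\tilde f$ are separated, so $\|mP_\theta\tilde f\|_{L^1L^2}\lesssim_KT_n\lambda_\theta^{-K}$ for every $K$. Multiplying by $\lambda_\theta^{2\sigma}$ and summing, we get
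\[
\limsup_{n\to\infty}\sum_\theta\lambda_\theta^{2\sigma+1}\|\kappa_\theta P_\theta\tilde v\|_{L^2_{t,x}}^2\lesssim2^{-j}\rho,
\]
with a constant independent of $j$ and $\rho$.

If $(x,\xi/|\xi|)$ is near $\cI_\rho$ and $p_\theta(\xi)\ne0$, then $\kappa_\theta(x)=1$. The nonnegative symbol $\sum\lambda_\theta^{2\sigma+1}\kappa_\theta^2p_\theta^2$ is therefore $\gtrsim|\xi|^{2\sigma+1}$ there, for large $\xi$. After inserting a spatial cutoff equal to $1$ on $B_{3\rho}$, the sharp G\aa rding inequality yields $\mu(\cI_\rho)\lesssim2^{-j}\rho$. Since $j$ is arbitrary, the lemma follows.
\end{proof}

\subsection{An escape function}

\begin{lemma}\label{l:zero}
We have $\mu=0$. Thus $v\to0$ in $L^2H^{\sigma+1/2}_{loc}$.
\end{lemma}

\begin{proof}
Let $L$ be large, let $\varphi\in C_c(B_L)$ with $0\le\varphi\le1$, and let $\rho\ge20L$. An \emph{$\epsilon$-curve} is a Lipschitz curve $\gamma=(x,\omega):[0,\tau]\to\bar B_{4\rho}\times S^{d-1}$ with $|\dot\gamma-\cH(\gamma)|\le\epsilon$.

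As $\epsilon\to0$, such curves converge along subsequences to integral curves. By nontrapping and Lemma~\ref{l:flow}, we can therefore fix $\epsilon=\epsilon(\rho,\varphi)>0$ with the following properties. All $\epsilon$-curves have bounded duration. Those which end in $\bar B_L$ satisfy $\int(\beta+\varphi)\,dt\le K_L+1$, and they satisfy $x\cdot\omega\le-\frac23|x|$ wherever $|x|\ge\rho/2$. Define
\[
q_0(x,\omega)=\sup\int_0^\tau\varphi(\gamma(t))\exp\Big(C_0\int_0^t\beta(\gamma(t'))\,dt'\Big)dt ,
\]
where the supremum is over $\epsilon$-curves starting at $(x,\omega)$. By compactness $q_0$ is upper semicontinuous. Stopping each curve at its last visit to $\bar B_L$, we see that
\[
0\le q_0\le K:=(K_L+1)e^{C_0(K_L+1)},
\]
and that $q_0=0$ where $|x|\ge\rho/2$ and $x\cdot\omega>-\frac23|x|$. Note that $K$ does not depend on $\rho$. By concatenation, every $\epsilon$-curve on $[0,h]$ satisfies
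\begin{equation}\label{dpp}
q_0(\gamma(0))\ge\int_0^h\varphi(\gamma)\,dt+\exp\Big(C_0\int_0^h\beta(\gamma)\,dt\Big)q_0(\gamma(h)).
\end{equation}

Let $q_1$ be the average of $q_0(x+y,O\omega)$ against a smooth probability density on $\R^d\times SO(d)$ supported near the identity. Then $q_1$ is smooth for $|x|<3\rho$. By Peano's theorem, an integral curve of $\cH$ starts at each point. Its images under the maps $(x,\omega)\mapsto(x+y,O\omega)$ are $\epsilon$-curves for a short time, if the density is concentrated enough. Apply \eqref{dpp} to these images, average, and let $h\to0$. We obtain
\[
\cH q_1+C_0\beta q_1\le-\varphi+\epsilon'\qquad(|x|<3\rho),
\]
where $\epsilon'\to0$ as the density concentrates.

Take $0\le\zeta\le1$ and use $q=\zeta(x/\rho)q_1$ in Lemma~\ref{l:prop}. The term in which $\cH$ falls on the cutoff is $O(K/\rho)$ and is supported in $\cI_\rho$. Letting $\epsilon'\to0$, we find
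\[
\int\varphi\,d\mu\lesssim K\rho^{-1}\mu(\cI_\rho).
\]
By Lemma~\ref{l:in}, the right side tends to zero as $\rho\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:large}}
We show that $\|v\|_{Z^\sigma}\to0$, which contradicts \eqref{contra}.

\emph{The interior part.} Let $y=\chi^iv$. By Lemma~\ref{l:zero} and \eqref{paraeq}, $y\to0$ in $L^2H^{\sigma+1/2}$ and $(i\p_t+A)y\to0$ in $L^2H^{\sigma-1/2}$. The operators $[S_k,A]$ and $A-A^*$ have order at most one. The energy identity for $S_ky$ thus gives $\sum_k2^{2k\sigma}\|S_ky\|_{L^\infty L^2}^2\to0$.

\emph{The exterior part.} Write $u^e=\chi^eu$, and define $u'^e$ and $v^e$ in the same way. Let
\[
g^i=(1-\zeta(4x/R))\big(g(u)-g(u^e)\big).
\]
This matrix is supported in $\bar B_{2R}$, bounded in $L^\infty C^1$, and $O(\epsilon_2)$ in $L^\infty$. Near the support of $\chi^e$ we have $g(u^e)+g^i=g(u)$. Therefore
\[
f^i:=\cL_{u^e,u'^e}v^e+A_{g^i}v^e
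\]
is supported in $\bar B_{2R}$. Subtracting $\chi^e\cL_{u,u'}v=0$, we see that it involves at most one derivative of $v$.

We claim that $f^i\to0$ in $L^2H^{\sigma-1/2}$. In case (I) this follows from the tame Moser estimate in Sobolev spaces and Lemma~\ref{l:zero}. In case (II) it follows from Lemma~\ref{l:zero}, \eqref{lower}, and the product estimates
\[
\|hy\|_{H^{r-1/2}}\lesssim\|h\|_{H^r}\|y\|_{H^{r-1/2}},\qquad
\|hy\|_{H^{r+1/2}}\lesssim\|h\|_{L^\infty}\|y\|_{H^{r+1/2}}+\|h\|_{H^{r+1/2}}\|y\|_{L^\infty}.
\]

With $g_k=g(u^e_{<k-5})$, Proposition~\ref{p:para} gives
\begin{equation}\label{ext}
(i\p_t+A_{g_k+g^i})P_\theta v^e=f_\theta+P_\theta f^i+[A_{g^i},P_\theta]v^e ,
\end{equation}
where the $f_\theta$ have total size $O(\epsilon_2\|v^e\|_\sigma)$.

We estimate the last two terms by the second bound in \eqref{Ybd}. Since $f^i$ and $g^i$ are supported in $\bar B_{2R}$ and the kernel of $P_\theta$ decays rapidly, we may drop the weight and replace $v^e$ by $y=\chi^iv^e$. The resulting errors tend to zero. Splitting $y$ into frequencies below, near and above $2^k$ gives, at each time,
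\begin{align*}
\Big(\sum_\theta\lambda_\theta^{2\sigma-1}\|[A_{g^i},P_\theta]y\|_{L^2}^2\Big)^{\frac12}\lesssim{}&\|\nabla g^i\|_{L^\infty}\|y\|_{H^{\sigma+1/2}}\\
&+\min\big(\|g^i\|_{H^{\sigma+1/2}}\|\nabla y\|_{L^\infty},\ \|g^i\|_{H^{\sigma+3/2}}\|y\|_{L^\infty}\big).
\end{align*}
In case (I) the first entry of the minimum is bounded by a local $H^{\sigma+1/2}$ norm of $v$. In case (II) the second entry tends to zero in $L^2_t$ by \eqref{lower}. So the last two terms in \eqref{ext} have total size $o(1)$.

It remains to check the hypotheses of Proposition~\ref{p:block} for $g_k+g^i$. This metric is within $O(\epsilon_2)$ of $I$, and its gradient is bounded. By Lemma~\ref{l:miz} and \eqref{Wbd}, $[\nabla(g_k+g^i)]_k\le C(u_0)2^{-k}$.

When $d=1$, $u^e$ satisfies \eqref{ut}, with $H_1$ and $H_2$ changed by bounded functions supported in $\bar B_{2R}$. Also $\p_tg^i=\p_xh_1+h_2$, with $h_1,h_2$ bounded and supported in $\bar B_{2R}$. Thus the quantity in \eqref{gt} is at most $C(u_0)2^{-k}$ as well.

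These bounds are needed only for $2^k>1/T_n\ge n$, and there $C(u_0)\le2^{k\delta}$ once $n$ is large. Hence \eqref{block} applies, and $\|v^e\|_\sigma\lesssim\epsilon_2\|v^e\|_\sigma+o(1)$. The implicit constant is independent of $u_0$, so $\|v^e\|_\sigma\to0$ if $\epsilon_2$ is small. \qed

\section{Proof of Theorems~\ref{t:small} and~\ref{t:large}}\label{s:proof}

\subsection{Smooth solutions}
For elliptic metrics we start from the following result \cite[Theorem 1.2 and Remark 1.3.1]{MMT3}. Let $g$ be uniformly elliptic with $g(0)=I$, and let $\sigma>\frac d2+2$. Each nontrapping datum in $l^1H^\sigma$ generates a unique nontrapping solution of \eqref{eq2} on a maximal interval $[0,T_{max})$. Uniqueness holds among the solutions in $Cl^1H^\sigma$ with finite local energy norm $l^1X^\sigma$. The time $T_{max}>0$ is lower semicontinuous in the datum. The same holds for \eqref{eq1} if $\sigma>\frac d2+3$.

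Higher regularity propagates up to $T_{max}$, as is also shown in \cite{MMT3}. It follows from the lower semicontinuity too, because $(u,\epsilon\nabla u)$ solves a system of the form \eqref{eq2} which is linear in the second component. Thus data in $l^1H^\infty=\bigcap_\sigma l^1H^\sigma$ give solutions which, by \eqref{crude}, are regular on compact subintervals of $[0,T_{max})$.

\subsection{Uniform lifespan}
Consider Theorem~\ref{t:large}(b). We may assume $u_0\neq0$, since $u_0=0$ is covered by Theorem~\ref{t:small}. Let $n$ and $C$ be as in Proposition~\ref{p:large}. Choose $n'\ge n$ so large that, for all $u\in\cU_{n'}$ and all $t$, the function $u(t)$ is nontrapping and
\begin{equation}\label{stay}
\|u(t)-u_0\|_{l^1H^{r+1}}\le2^{-n}/(4C_1).
\end{equation}
This is possible by Lemma~\ref{l:flow}. Let $M=C_2C(\|u_0\|_{l^1H^s}+1)$ with $C_2$ large, and let $T=T(n',M)$.

Let $u$ be a smooth solution with $\|u(0)-u_0\|_{l^1H^s}$ small. Suppose that $\|u\|_{Z^s[0,T']}\le M$ for some $T'<\min(T,T_{max})$. By \eqref{inU}, $u\in\cU_{n'}$ on $[0,T']$. So \eqref{ap1} improves the bound to $M/C_2$. Applying \eqref{crude} on $[T',T'+h]$, we recover $\|u\|_{Z^s[0,T'+h]}\le M$ for small $h$. The bound holds for small $T'$ by \eqref{crude}, and it passes to increasing limits of $T'$ by monotone convergence. It therefore holds for all $T'<\min(T,T_{max})$, and so does \eqref{ap1} with $\sigma=N$.

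If $T_{max}\le T$, then $u(t)$ converges in $l^1H^{N-1}$ to a nontrapping limit as $t\to T_{max}$. Since $N-1>\frac d2+2$, the solution would extend. Hence $T_{max}>T$.

For Theorem~\ref{t:small}(b) with $g_0=I$, modify $g$ away from the origin so that it is uniformly elliptic. Small data are nontrapping by Lemma~\ref{l:flow} with $u_0=0$. The same argument, now with Proposition~\ref{p:small}, $M=C_2C\epsilon_0$ and $T=1$, gives regular solutions on $[0,1]$.

If $g_0$ is indefinite, then $d\ge2$, and we add $i\nu\Delta^2u$ to the left side of the equation. The semigroup $e^{-\nu t\Delta^2}$ maps $l^1H^{\sigma-2}$ to $l^1H^\sigma$ with norm $O_\nu(t^{-1/2})$. For data in $l^1H^\infty$, a contraction argument gives a solution in $Cl^1H^\infty$, which continues as long as its $l^1H^N$ norm stays bounded.

By Remark~\ref{r:visc}, the bound \eqref{ap1} in Proposition~\ref{p:small} holds for these solutions uniformly in $\nu$. The bootstrap above then bounds them in $\bX^s$ and $\bX^N$ on $[0,1]$. As $\nu\to0$, a subsequence converges locally uniformly together with its spatial derivatives of order at most two. By Fatou's lemma the limit is a regular solution with the same bounds.

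\subsection{Rough solutions and continuous dependence}
We use the Bona--Smith argument \cite{BS} with frequency envelopes. Let $\phi\in l^1H^s$ be sufficiently small, respectively sufficiently close to $u_0$. For large $h$ let $u^h$ be the regular solution with datum $\phi_{<h}$. Set
\[
e_h=\sum_k2^{-\frac12|k-h|}2^{ks}\|S_k\phi\|_{l^1_kL^2},\qquad\|e\|_{\ell^2}\lesssim\|\phi\|_{l^1H^s}.
\]
By \eqref{ap1} and \eqref{ap2},
\[
\|u^h\|_{Z^N}\lesssim2^{h(N-s)}e_h,\qquad\|u^{h+1}-u^h\|_{Z^r}\lesssim2^{-h(s-r)}e_h .
\]
Since $N-s\ge1$ and $s-r\ge1$, these imply $2^{ks}\nu_k(u^{h+1}-u^h)\lesssim2^{-|k-h|}e_h$. Thus $u^h$ converges in $Z^s$ to a solution $u\in C([0,T];l^1H^s)$, and
\begin{equation}\label{tail}
\|u-u^h\|_{Z^s}^2\lesssim\sum_{h'\ge h}e_{h'}^2 .
\end{equation}
The bound \eqref{ap2} passes to the limit.

Suppose that a sequence of data converges in $l^1H^s$. Their envelopes converge in $\ell^2$, so the right side of \eqref{tail} tends to zero uniformly along the sequence as $h\to\infty$. For fixed $h$, the corresponding solutions $u^h$ converge in $Z^r$ and are bounded in $Z^N$. Hence they converge in $Z^s$. This proves continuous dependence.

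\subsection{Uniqueness}
Let $u'\in Z^s$ be a solution with $u'(0)=u(0)$, and suppose that $u'(t_0)=u(t_0)$. For large data, \eqref{stay} and \eqref{inU} show that $u^h$ and $u'$ belong to $\cU_n$ on an interval $[t_0,t_0+T']$, after a time translation. Here $T'>0$ is independent of $h$ and $t_0$. For small data, Lemma~\ref{l:short} with $\phi=0$ shows that both are small in $\bX^{r+1}$ on such an interval. In either case \eqref{ap2} applies to $u^h-u'$. Letting $h\to\infty$ gives $u=u'$ on $[t_0,t_0+T']$, and we iterate. This completes the proof of part (b) of both theorems.

\subsection{The equation \eqref{eq1}}\label{s:red}
If $u$ is a smooth solution of \eqref{eq1}, then $U=(u,u_1,\dots,u_d)$ with $u_l=\p_lu$ solves
\begin{align*}
(i\p_t+A_{g(U)})u&=F(U)+\p_j(g^{jk}(U))\,\p_ku,\\
(i\p_t+A_{g(U)})u_l&=\p_l(F(U))+\p_j(g^{jk}(U))\,\p_ku_l-\p_l(g^{jk}(U))\,\p_ju_k .
\end{align*}
This is a system of the form \eqref{eq2}, \eqref{gF}, to which part (b) applies with exponent $s-1$.

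Conversely, a smooth solution $U$ with data $(\phi,\nabla\phi)$ keeps the form $(u,\nabla u)$. The set of times at which it has this form is closed. It is also open to the right, by local existence for \eqref{eq1} and uniqueness for the system. In the indefinite case we argue in the same way with the regularized equations, since $\Delta^2$ commutes with differentiation. The form $(u,\nabla u)$ is preserved by frequency truncation of the data and by limits. Part (a) of both theorems follows. \qed

\section{Proof of Theorem~\ref{t:ill}}\label{s:ill}

\subsection{High frequency profiles}
Let $e$ be a unit vector and $\tau_0>0$. Suppose that $(i\p_t+A_{g_0})u^\lambda=f^\lambda$ and $\|u^\lambda\|_{L^\infty H^s}\le M$ on $[0,\tau_0/\lambda]$, where $\lambda\to\infty$. With $\Phi=\lambda(x\cdot e-\tau\,g_0e\cdot e)$, define the \emph{profile}
\[
a^\lambda(\tau,x)=\lambda^se^{-i\Phi}u^\lambda(\tau/\lambda,x).
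\]
It solves
\begin{equation}\label{prof}
(\p_\tau+2g_0e\cdot\nabla)a^\lambda=i\lambda^{-1}A_{g_0}a^\lambda-i\lambda^{s-1}e^{-i\Phi}f^\lambda .
\end{equation}
For Schwartz $\varphi$ we have $\lambda^s\|e^{i\Phi}\varphi\|_{H^{-s}}\lesssim\|\varphi\|_{H^s}$, and the left side tends to $\|\varphi\|_{L^2}$. So $a^\lambda$ is bounded in $L^\infty H^{-s}$, and every weak limit satisfies $\|a\|_{L^\infty L^2}\le M$.

In each example we perturb the data by $\lambda^{-s}e^{i\lambda x\cdot e}\psi$ with $\psi\in C_c^\infty$. The $l^1H^s$ norm of this perturbation is $O(\|\psi\|_{L^2})+o(1)$. We assume that solutions bounded by $M$ exist for a sequence $\lambda\to\infty$. We then compute the limit $a$ and find $\|a\|_{L^\infty L^2}>M$, a contradiction.

\subsection{The backgrounds}
For $d\ge2$ write $x=(x_1,x')$. Take real Schwartz functions $\varphi_1(x_1)$ and $\varphi_2(x')$ with compactly supported Fourier transforms, such that $0\notin\supp\hat\varphi_2$ and the numbers $\int\varphi_1$, $\p_2\varphi_2(0)$, $\Delta\varphi_2(0)$ are nonzero. For $\ell=1,2$ set
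\[
\phi=\epsilon\sum_{j=1}^Jj^{-1}2^{-j(\ell+1)}\varphi_1(2^{-j}x_1)\varphi_2(2^jx').
\]
Then $\|\phi\|_{l^1H^{d/2+\ell}}\lesssim\epsilon$ uniformly in $J$. The integral over the $x_1$ axis of $\p_2\phi$ if $\ell=1$, and of $\Delta\phi$ if $\ell=2$, has size $\epsilon\log J$. We let $G(p)=\Re p_2$.

For $d=1$ we let $G(p)=e^{|p|^4}-1$ and
\[
\phi=\epsilon J^{-\frac12}\sum_{j=1}^J2^{-j}\varphi_2(2^jx),
\]
where $\varphi_2$ is as above with $\varphi_2'(0)=1$. Then $\|\phi\|_{l^1H^{3/2}}\lesssim\epsilon$, and $\phi'\ge\frac\epsilon2J^{1/2}$ on an interval of length $\sim2^{-J}$. Thus $\int G(\phi')\,dx\to\infty$ as $J\to\infty$.

\subsection{Proof of (b)}
Take $m=3$, $g=I$ and $F=(G(\nabla u_3)\p_1u_2,0,0)$. The data are $(0,\lambda^{-s}e^{i\lambda x_1}\psi,\phi)$, with $\ell=1$. The components $u_2$ and $u_3$ are free waves. By \eqref{prof} with $e=e_1$, the limit profile of $u_1$ solves
\begin{equation}\label{lim}
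(\p_\tau+2\p_1)a=V(x)\,\psi(x-2\tau e_1),\qquad a(0)=0,
\end{equation}
with $V=G(\nabla\phi)$. Hence
\[
a(\tau_0,x+2\tau_0e_1)=\tfrac12\psi(x)\int_0^{2\tau_0}V(x+ye_1)\,dy .
\]
Choose $\tau_0$ large, and choose $\psi$ supported very near $-\tau_0e_1$ with $\|\psi\|_{L^2}=\epsilon$. Then $\|a(\tau_0)\|_{L^2}\ge\frac\epsilon4|\int V(ye_1)\,dy|$. This exceeds $M$ if $J$ was chosen large enough.

\subsection{Proof of (a)}
Take $m=2$ and consider
\[
iu_t+(1+h)\Delta u=0,\qquad h=\tfrac12\sin(2\Re\p_1u_2).
\]
The data are $(\phi,\lambda^{-s}e^{i\lambda x_1}\psi)$, with $\ell=2$. Since $h$ is real and $s>2$, the norm $\|\nabla u_2\|_{L^2}$ is conserved. Interpolating with the assumed $H^s$ bound, we get
\[
\|\nabla u_2\|_{L^2}\lesssim\lambda^{1-s},\qquad\|\Delta u_2\|_{L^2}\lesssim\lambda^{2-s}.
\]
Thus $\lambda^{s-1}\|h\Delta u_2\|_{L^1}\lesssim\lambda^{2-s}\to0$. By \eqref{prof}, the profile of $u_2$ with $e=e_1$ tends to $\psi(x-2\tau e_1)$, and its profile with $e=-e_1$ tends to $0$. Both limits hold in $\mathcal S'(\R^d)$, uniformly in $\tau$.

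Now let $e=e_1$. We have $h=\frac12(\p_1u_2+\p_1\bar u_2)+O(|\nabla u_2|^2)$ and $|h|\le|\nabla u_2|$. It follows that $\lambda^{s-1}e^{-i\Phi}h$ is bounded in $L^\infty L^2$ and converges weakly to $\frac i2\psi(x-2\tau e_1)$.

The equation also gives $\|u_1-\phi\|_{L^2}\lesssim\lambda^{-1}$ on $[0,\tau_0/\lambda]$. By interpolation, $\Delta u_1\to\Delta\phi$ strongly in $L^\infty L^2$. The limit profile of $u_1$ therefore solves \eqref{lim} with $V=-\frac12\Delta\phi$, and we conclude as in (b).

\subsection{Proof of (c)}
After a rotation, $A_{g_0}=2\p_1\p_2+\sum_{j>2}\pm\p_j^2$. Take $m=3$ and
\[
F=(u_3\p_2\bar u_2,\ -u_3\p_2\bar u_1,\ 0),\qquad u_0=(0,0,\phi),
\]
where now $0\le\phi\in C_c^\infty$ and $\phi=3$ on $B_2$. We perturb the data by setting $u_1(0)=\bar u_2(0)=\lambda^{-s}e^{i\lambda x_2}\psi$, where $0\le\psi\in C_c^\infty(B_1)$ is small and not identically zero.

The direction $e=e_2$ is null, so $\Phi=\lambda x_2$. The limit profiles $a$ of $u_1$ and $b$ of $\bar u_2$ solve
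\[
(\p_\tau+2\p_1)a=\phi\,b,\qquad(\p_\tau-2\p_1)b=\phi\,a,\qquad a(0)=b(0)=\psi .
\]
The solution of this system is unique, smooth, nonnegative and supported in $|x'|<1$. In the region $|x_1|\le\pi/2$, the sum $p=a+b$ satisfies $p_{\tau\tau}=4\p_1^2p+9p$. Let
\[
I(\tau)=\int_{|x_1|<\pi/2}p\cos x_1\,dx .
\]
Since $p\ge0$, two integrations by parts give $I''\ge5I$. Also $I'(0)=3I(0)>0$. Hence $I(\tau)\to\infty$, and so $\|a(\tau_0)\|_{L^2}+\|b(\tau_0)\|_{L^2}>2M$ for large $\tau_0$. \qed

\end{document}
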